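\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Eh}{\hat{\mathbb E}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Solutions in every homotopy class of paths]{Solutions of the planar $N$-body problem in every homotopy class of paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Marchal's theorem, minimizing the action joins any two configurations of $N$ bodies by a collision-free solution. It gives no control over how the bodies wind around one another. We prove that for every $N\ge3$ there is an open set of masses for which any two collision-free planar configurations are joined, modulo rotation, by a solution in \emph{every} homotopy class. The energy is negative and the angular momentum is small, and neither depends on the class. For the same masses, every collision-free configuration is the starting point of bounded motions which follow any prescribed infinite braid. The solutions begin as free time minimizers and then pass repeatedly near total collision. The proof rests on the fact that a minimizer cannot tend to a spiraling central configuration.
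\end{abstract}
\maketitle

\section{Introduction and Results.}

Place $N$ bodies in the plane, choose where they are to end up, and choose how they are to wind around each other on the way. Can gravity alone carry out these instructions?

If the winding is left free, the answer is yes. Marchal \cite{Marchal} and Chenciner \cite{Chenciner} proved that an action minimizer with fixed ends has no interior collision. This is the basis of the theory of free time minimizers \cite{DM,MMS}, and of the theorems that launch a parabolic or hyperbolic motion from an arbitrary configuration \cite{MV1,MV2,PT}. If the winding is prescribed, minimization succeeds for strong forces \cite{Mont98}. For Newton's force it fails, because a collision costs finite action and lets a minimizing sequence escape from its class \cite{Gordon,Mont02}. Moeckel and Montgomery \cite{MM} got around this for closed loops of three nearly equal masses, by using the dynamics near triple collision. See \cite[Chapter 3]{Mont25} for the history.

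We treat paths with arbitrary endpoints and any number of bodies. Let $\E$ be the space of planar configurations with center of mass at the origin, $\Eh$ its collision-free part, and $M=\Eh/S^1$ the quotient by rotations. The fundamental group of $M$ is the pure braid group on $N$ strands modulo its center.

\begin{theorem}\label{main}
For every $N\ge3$ there is a nonempty open set of masses with the following property. Let $x,y\in\Eh$. For every $h<0$ close enough to $0$ there is a $J_0>0$ such that, if $0<|J|<J_0$, then every path in $M$ from $[x]$ to $[y]$ is homotopic, with fixed endpoints, to the projection of a collision-free solution with energy $h$ and angular momentum $J$.
\end{theorem}

In particular, infinitely many solutions on one level of energy and angular momentum join $[x]$ to $[y]$. The motions of \cite{MV1,MV2,PT} all escape to infinity. Our second theorem launches bounded ones, with any braiding we like.

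\begin{theorem}\label{infinite}
Take the masses, $x$, $h$ and $J$ as in theorem \ref{main}, with $y=x$. There are a contractible open set $D\subset M$ and a path $\beta$ from $D$ to $[x]$ with the following property. Let $g_1,g_2,\dots$ be any sequence in a finite subset of $\pi_1(M,[x])$. Then some solution $q:[0,\infty)\to\Eh$ with $q(0)=x$, energy $h$ and angular momentum $J$ stays in a compact subset of $\Eh$, and visits $D$ at times $t_n\to\infty$ such that $q|_{[0,t_n]}$, closed up through $D$ and $\beta$, represents $g_1\cdots g_n$.
\end{theorem}

The open set consists of masses with $m_1\approx m_2\gg m_3\gg\dots\gg m_N$. We do not know whether the theorems hold for all masses, or for $J=0$. We do not prescribe the travel time or the final rotation angle.

\subsection{Spiraling and nested central configurations}
Moeckel, Montgomery and S\'anchez Morgado \cite{MMS} showed that a free time minimizer cannot tend to an Euler configuration whose eigenvalues are nonreal, or \emph{spiraling}. We choose the masses so that every central configuration spirals, except for finitely many nondegenerate minima of the potential. We call these minima \emph{stations}. Minimizers that run into total collision must then arrive at stations.

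Stations are built by placing each new light body at an equilibrium of the earlier ones, as in Xia \cite{Xia}. We connect them by solutions that begin and end in total collision. A little angular momentum turns each collision into a near miss, so these solutions can be strung together. This last mechanism is due to Moeckel \cite{Moeckel}, for three bodies. Our version uses generating functions, in the manner of Bolotin and Negrini \cite{BN}, and needs no transversality.

\section{The key lemmas}

\subsection{For the topology}
A \emph{bridge} is a compact set of solutions which leave total collision in the shape of one station and return in the shape of another, and which minimize the action in all directions but one (definition \ref{def:bridge}). It determines a homotopy class of paths in $M$.

\begin{lemma}\label{generate}
For every $N\ge3$ there is a nonempty open set of masses for which conclusions (i) and (ii) of proposition \ref{stations} hold, and for which every path in $M$ between two stations is homotopic to a product of bridges from a fixed finite family.
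\end{lemma}

The proof, in sections \ref{sec:massless} and \ref{sec:gen}, adds the bodies one at a time.

\subsection{For the dynamics}
\begin{lemma}\label{shadow}
Take masses as in lemma \ref{generate}, $x,y\in\Eh$, and $h<0$ close to $0$. There are paths $\beta_x,\beta_y$ in $M$ from $[x],[y]$ to stations $c_x,c_y$, and a $J_0>0$, with the following property. If $0<|J|<J_0$ and $b_1\cdots b_k$, $k\ge1$, is a product of bridges of the finite family leading from $c_x$ to $c_y$, then the class $\beta_xb_1\cdots b_k\beta_y^{-1}$ contains a solution with energy $h$ and angular momentum $J$. For fixed $J$ these solutions lie in one compact subset of $\Eh$, and the time spent following each bridge is bounded above and below.
\end{lemma}

This lemma and both theorems are proved in section \ref{sec:shadow}.

\section{Set-up}

We identify the plane with $\C$, give $\E$ the mass inner product, and write
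\[
U(q)=\sum_{i<j}\frac{m_im_j}{|q_i-q_j|},\qquad L=\tfrac12\|\dot q\|^2+U(q).
\]
As coordinates we use the Jacobi vectors $\zeta_2,\dots,\zeta_N$, where $\zeta_k$ points from the center of mass of the first $k-1$ bodies to body $k$.

\subsection{Pulsating coordinates}
Put
\[
\rho(\tau)=\sqrt2\sech(\tau/\sqrt2),\qquad \kappa=\rho'/\rho,\qquad dt=\rho^3d\tau .
\]
Then $\kappa'<0$, and $\kappa\to1/\sqrt2$ as $\tau\to-\infty$. The function $\rho^2$ is the radial Kepler motion of period $2\pi$: we have $\rho^2=1-\cos\vartheta$ with $d\vartheta=\rho\,d\tau$. Substitute $q=\rho^2Z$ and integrate by parts. The action of a path from total collision to total collision in time $2\pi$ becomes
\[
A(Z)=\int_\R\rho\left(\tfrac12\|Z'\|^2+V(Z)\right)d\tau,\qquad V(Z)=\tfrac12\|Z\|^2+U(Z),
\]
and Newton's equations become
\begin{equation}\label{EL}
Z''+\kappa Z'=\nabla V(Z).
\end{equation}
By the Lagrange--Jacobi identity, a solution which converges at both ends has energy $-A(Z)/6\pi$. Multiplying lengths by $\lambda^2$ and times by $\lambda^3$ multiplies the action by $\lambda$ and the energy by $\lambda^{-2}$.

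Add a body of mass $m$, with Jacobi vector $z$, to bodies of total mass $\mu$. With $\tilde m=m\mu/(m+\mu)$, the new action is
\begin{equation}\label{split}
A_m(Z,z)=A(Z)+\tilde mB^m_Z(z),\qquad B^m_Z(z)=\int_\R\rho\left(\tfrac12|z'|^2+\Omega^m_Z(z)\right)d\tau,
\end{equation}
\[
\Omega^m_Z(z)=\tfrac12|z|^2+\Big(1+\frac m\mu\Big)\sum_j\frac{m_j}{|z-Z_j|}.
\]
We drop the superscript when $m=0$. The equations of motion are smooth in $m$ at $m=0$, where they describe the restricted problem.

We use Marchal's theorem in two forms. A local minimizer of the planar $N$-body action with fixed ends has no interior collision \cite{Marchal,Chenciner}. The same holds for a massless body in the field of a collision-free solution \cite[Theorem 2.1]{CY}.

\subsection{Stations}
The critical points of $V$ are central configurations. We identify those that differ by a rotation. A critical point of $V$ or of $\Omega_Z$ is \emph{spiraling} if its Hessian has an eigenvalue below $-1/8$. This is the condition $\nu>1/8$ of \cite{MMS}. A nondegenerate local minimum of $\Omega_Z$ is a \emph{well}.

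Take $m_1=m_2=\frac12$. The only station for two bodies is $(-\frac12,\frac12)$. Let $c$ be a station for $n$ bodies and $p$ a well of $\Omega_c$. For small $m_{n+1}$ the implicit function theorem gives a central configuration near $(c,p)$. These are the stations for $n+1$ bodies.

Let $c^\perp$ be the complex orthogonal complement of $c$, and let $H$ be the restriction of $D^2V(c)$ to it. For compactly supported $w:\R\to c^\perp$ put
\[
Q_H(w)=\int_\R\Big[\cosh\sigma\left(\|w_\sigma\|^2+2\la Hw,w\ra\right)+4\la iw,w_\sigma\ra\Big]d\sigma .
\]

\begin{prop}\label{stations}
If $m_3,\dots,m_N$ are chosen successively small enough, the following hold for the first $n$ bodies, $2\le n\le N$.
\begin{enumerate}[(i)]
\item Every central configuration is a station or is spiraling.
\item At each station $H>0$, and $Q_H(w)\ge\ep\int\cosh\sigma\,\|w\|^2d\sigma$ for some $\ep>0$.
\item At each station $c$ the critical points of $\Omega_c$ are nondegenerate, and each is a well or is spiraling. The two eigenvalues at a well differ by more than $1/8$.
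\end{enumerate}
Statements (i) and (ii) survive small changes of all the masses.
\end{prop}

The proof is in the appendix.

\subsection{Tails}\label{tails}
Regard $\rho$ as an extra variable in \eqref{EL}. The rotations of a station $c$ then form a normally hyperbolic circle of restpoints at $\rho=0$. As in \cite[Lemma 2]{MMS}, its unstable manifold is a graph over the configuration variables. So for large $\tau_0$, each point close to the circle is the value at $-\tau_0$ of a unique solution which stays close to the circle for $\tau\le-\tau_0$. We call this solution a \emph{tail}. It converges exponentially to a point of the circle. It depends smoothly on its endpoint and on the masses, down to and including $m=0$ in \eqref{split}. Tails at $+\infty$ are defined in the same way.

For positive masses, \emph{a tail is the unique minimizer among paths with its endpoint that stay in a small ball about a point of the circle.} Indeed, suppose $\kappa\ge\kappa_0>\frac12$ on $(-\infty,-\tau_0]$ and $\eta(-\tau_0)=0$. Then
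\[
\kappa_0\int\rho\|\eta\|^2\le\int\rho'\|\eta\|^2=-2\int\rho\la\eta,\eta'\ra,
\qquad\text{so}\qquad \int\rho\|\eta'\|^2\ge\frac{\kappa_0^2}4\int\rho\|\eta\|^2 .
\]
On a small ball $D^2V\ge-1/16$, so the action is strictly convex on these paths. The radius of the ball, in Jacobi coordinates, can be kept fixed as $m\to0$, since the mixed terms of $D^2V$ are $O(\sqrt m)$ in the mass metric.

\subsection{Bridges}
Distances between paths are always uniform distances.

\begin{definition}\label{def:bridge}
A {\rm bridge} from the station $c_-$ to the station $c_+$ is a nonempty compact set $K$ of solutions $\R\to\Eh$ of \eqref{EL}, together with a smooth compactly supported $\xi:\R\to\E$ whose $\zeta_2$ component is zero. The members of $K$ have $\zeta_2(0)>0$, tend to rotations of $c_\pm$ as $\tau\to\pm\infty$, are homotopic in $M$, and have the same action $a$. We require:
\begin{enumerate}[(B1)]
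\item $A''(Z)(\xi,\xi)<0$ for $Z\in K$.
\item If $Z$ is close enough to $K$, $\zeta_2(0)>0$ and $A'(Z)\xi=0$, then $A(Z)\ge a$, with equality only if $Z\in K$.
\end{enumerate}
\end{definition}

Since $\rho$ is even, the time reversal of a bridge is a bridge in the inverse class. We will use two further remarks repeatedly.

First, an integration by parts shows that $A'(Z)\xi$ involves no derivative of $Z$. So the constraint $A'(Z)\xi=0$ is preserved by locally uniform limits, and the direct method applies on it.

Second, a constrained minimizer near $K$ is a true solution. Testing with $\xi$ and using (B1) shows that the multiplier of the constraint is zero. The condition $\zeta_2(0)>0$ has no multiplier, because $A$ is invariant under rotation.

\section{Minimizers for a massless body}\label{sec:massless}

\subsection{Minimizers end at wells}
Consider an action $\int\rho(\frac12|z'|^2+W_\tau(z))\,d\tau$, where $W_\tau$ is a positive definite quadratic form plus $\sum\mu_j/|z-a_j(\tau)|$. Suppose that the $a_j$ tend to distinct points as $\tau\to\pm\infty$, with $a_j'$ and $a_j''$ exponentially small. Suppose also that the limits $W_\pm$ have finitely many critical points, each a well or spiraling. We say that a collision-free solution $z$ has \emph{minimizing ends} if, on each half-line $\pm\tau\ge\tau_1$, it stays in a compact part of an open disc and minimizes the action among paths in that disc with the same endpoint.

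\begin{lemma}\label{ends}
\begin{enumerate}[(A)]
\item A minimizing end converges to a well.
\item Let a family of pairs $(a,z)$ with minimizing ends be compact for locally uniform convergence. Suppose that $\tau_1$, the discs and the decay rates are common to all members, and that $W_\pm$ are common up to rotation. Then there is a nonempty subfamily, compact in the uniform norm, whose members have the same limiting wells and the same homotopy class, and which contains every member uniformly close to it.
\end{enumerate}
\end{lemma}

\begin{proof}
(A) Consider $\tau\to-\infty$. Compare $z$ with a path that rests until time $\tau-1$ and then moves to $z(\tau)$. The move can be made with bounded action: if $z(\tau)$ is near some $a_j$, approach it radially at the rate $s^{2/3}$. Since $\rho$ decays exponentially, we get
\begin{equation}\label{unit}
\int_{\tau-1}^\tau\left(|z'|^2+W\right)\le C .
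\end{equation}
Choose a vector field $Y(\tau,z)$ that equals $a_j'$ near $a_j$ and is $O(e^{\gamma\tau})$ together with its first derivatives. The singular terms in $\partial_\tau W+\la\nabla W,Y\ra$ cancel. Hence $\mathcal E=\frac12|z'|^2-W-\la z',Y\ra$ satisfies
\[
\mathcal E'=-\kappa|z'|^2+O(e^{\gamma\tau})(1+|z'|^2).
\]
By \eqref{unit} the error term is integrable and $\mathcal E$ has bounded means. So $\int_{-\infty}|z'|^2<\infty$. On remote unit intervals $z$ is therefore nearly constant, and \eqref{unit} keeps it away from the $a_j$. The equation of motion then gives $z'\to0$ and $\nabla W\to0$. Thus $z$ tends to a critical point $p$.

If $\lambda<-1/8$, the solutions of $u''+u'/\sqrt2=\lambda u$ oscillate, so $\int e^{\tau/\sqrt2}(u'^2+\lambda u^2)<0$ for some $u$ of compact support. If $p$ were spiraling, remote translates of $u$ would give negative second variations of $z$. This is the argument of \cite[Lemma 1]{MMS}. Hence $p$ is a well.

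(B) Integrating $\mathcal E'$ gives, uniformly over the family as $\tau\to-\infty$,
\begin{equation}\label{dissip}
-\mathcal E(\tau)-W_-(p_-)=\int_{-\infty}^\tau\kappa|z'|^2+o(1).
\end{equation}
Among the pairs of limiting wells that occur, choose $(p_-,p_+)$ to maximize $W_-(p_-)+W_+(p_+)$. Let members $z_n$ with these limits converge locally to a member $z$ with limits $p_\pm'$. Apply \eqref{dissip} to $z_n$ at a fixed remote time and let $n\to\infty$. We find $W_-(p'_-)\ge W_-(p_-)$, and likewise at $+\infty$. By maximality both are equalities. So the integrals in \eqref{dissip} are small, uniformly in large $n$. As in (A), the $z_n$ then stay near a single critical point on the whole half-line. Hence $p'_\pm=p_\pm$ and the convergence is uniform.

The members with limits $p_\pm$ thus form a uniformly compact set. The limiting wells and the homotopy class are locally constant in the uniform norm. Keep the members in one class.
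\end{proof}

\subsection{Two model problems}
Write $z=z_1+iz_2$, and let $B$ be the action with potential
\[
W(z)=\tfrac12(\alpha z_1^2+\beta z_2^2)+\sum_j\frac{\mu_j}{|z-e_j|}.
\]
In the \emph{two-center model}, $\alpha=\beta=1$, $\mu_j=\frac12$ and $e_j=\pm\frac12$. In \emph{Hill's model}, $\beta>0$, $\alpha-\beta>\frac18$, and there is one center, of mass $1$, at the origin. The centers cut the real axis into \emph{gaps}. Each model has two wells $\pm p$ on the imaginary axis, which are its global minima. Its other critical points are spiraling saddles, one in each gap (see the appendix).

\begin{lemma}\label{model}
For each gap of either model there is a collision-free solution $z_0$ from $p$ to $-p$ which lies in the upper half plane for $\tau<0$, crosses the gap at $\tau=0$, lies in the lower half plane for $\tau>0$, and never meets a well. There is a smooth $\xi$ of compact support with $B''(z_0)(\xi,\xi)<0$, such that every $z\ne z_0$ close to $z_0$ with $B'(z)\xi=0$ has $B(z)>B(z_0)$.
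\end{lemma}

\begin{proof}
Minimize the action on $(-\infty,0]$ over paths with $z(0)$ in the closed gap. Minimizers exist. They are bounded, because radial projection onto a large disc lowers the action. By reflection we may take $z_2\ge0$. Write $r_j=|z-e_j|$.

\emph{No interior collision.} We use the convexity of $1/r$ in $r^2$ (compare \cite{CF}). Replace $z_2$ by $(z_2^2+\ep\varphi^2)^{1/2}$, where $\varphi$ has compact support in $(-\infty,0)$. The kinetic and quadratic terms grow by at most $C\ep$. By monotone convergence, the decrease of the singular terms divided by $\ep$ tends to $\frac12\int\rho\varphi^2\sum\mu_jr_j^{-3}$. So this integral is finite. At a collision time $\tau_*$ we would have $r_j\le C|\tau-\tau_*|^{1/2}$, and the integral would diverge if $\varphi(\tau_*)\ne0$.

\emph{No collision at $\tau=0$.} In Hill's model we may assume that the gap is $(0,\infty)$ and that $z_1\ge0$. The same argument then applies to $z_1$, with $\varphi(0)\ne0$.

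In the two-center model, $W-W(p)=\frac12g(r_1)+\frac12g(r_2)$ with $g(r)=r^2/2+1/r-3/2\ge0$. Measure the action from that of the constant path $p$. A path with $r_j(0)=0$ has action at least $\frac12\int\rho(\frac12r_j'^2+g(r_j))$. Apart from the constant in $g$, this integral is the Kepler action of $\rho^2r_j$, which goes from collision to collision in time $\pi$. That action is at least $3\pi2^{-1/3}$ \cite{Gordon}. So the path has action at least
\[
\tfrac{3\pi}2\left(2^{-1/3}-\tfrac12\right)>1.38 .
\]
For the outer gaps, the constant paths $z=\pm1.2$ have action $\frac\pi2(g(0.7)+g(1.7))<1.12$. For the middle gap take $z=i\frac{\sqrt3}2\cos(\vartheta/2)$, $0\le\vartheta\le\pi$. Its kinetic term is $9\pi/128$. Since $g$ is convex in $r^2$, its potential term is at most $5\pi/16$. The sum is below $1.21$. So no minimizer ends at a center.

\emph{Shape of the minimizers.} By lemma \ref{ends}(A) each minimizer tends to $p$. Its component $z_2\ge0$ solves
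\begin{equation}\label{vertical}
(\rho z_2')'=\rho\Big(\beta-\sum\mu_jr_j^{-3}\Big)z_2 .
\end{equation}
Hence $z_2>0$ for $\tau<0$ and $z_2'(0)<0$. The free boundary gives $z_1'(0)=0$. A minimizer that met $p$ would be constant up to that time, hence always, which is impossible.

\emph{An isolated minimizer.} For $\eta(0)=0$, equation \eqref{vertical} turns the second variation into
\[
\int\rho\Big[z_2^2\,\big|(\eta/z_2)'\big|^2+(\alpha-\beta)\eta_1^2+3\sum\mu_jr_j^{-5}\la z-e_j,\eta\ra^2\Big]d\tau .
\]
If this vanishes, then $\eta/z_2$ is a constant vector orthogonal to $z(\tau)-e_j$ for all $\tau$, so $\eta=0$. Since also $D^2W(p)>0$, the linearized Dirichlet problem is invertible on bounded functions. By the analytic implicit function theorem, the solutions close to a minimizer which end on the gap form an analytic family, parameterized by the endpoint. Let $z_0$ be a minimizer whose endpoint is furthest to the right. If it were not isolated, the action would be constant on its family, and there would be minimizers ending further right. So $z_0$ is isolated.

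\emph{The direction $\xi$.} Extend $z_0$ to a solution on $\R$ by $z_0(\tau)=\overline{z_0(-\tau)}$. Differentiating $z_0''+\kappa z_0'=\nabla W$ gives
\[
B''(z_0)(z_0',z_0')=\int\rho\,\kappa'|z_0'|^2\,d\tau<0 .
\]
Let $\xi$ be $z_0'$, cut off far away. Suppose $z$ is close to $z_0$ and $B'(z)\xi=0$. The function $u\mapsto B(z+u\xi)$ is strictly concave near $0$, with its maximum at $0$. Since $\xi_2(0)\ne0$, there is a small $u$ for which $z+u\xi$ meets the gap at $\tau=0$. Both halves of that path are competitors in our minimization, so $B(z)\ge B(z+u\xi)\ge B(z_0)$. Equality forces $u=0$, and then $z=z_0$ because $z_0$ is isolated.
\end{proof}

\subsection{Restricted bridges}
A \emph{restricted bridge} is a uniformly compact set $K^+$ of collision-free solutions $(Z,z)$ of the restricted problem, all homotopic, with the same limiting wells and the same value $B_Z(z)=b$. It must be of one of two kinds.
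\begin{itemize}
\item A \emph{lift} of a bridge $K$. Here $Z\in K$. Every pair close to $K^+$ with $Z\in K$ has $B_Z(z)\ge b$, with equality only on $K^+$.
\item A \emph{move} over a station $c$. Here $Z\equiv c$. The paths $z$ satisfy (B1) and (B2) for the functional $B_c$ and some $\xi:\R\to\C$, with the condition on $\zeta_2$ omitted.
\end{itemize}

\begin{lemma}\label{lift}
Every bridge has a lift.
\end{lemma}

\begin{proof}
Minimize $B_Z(z)$ over all $Z\in K$ and all paths $z$. Radial projection shows that the minimizers are uniformly bounded. They form a compact family for locally uniform convergence, and they are collision-free by \cite{CY}. By subsection \ref{tails} the paths $Z$ converge at a uniform exponential rate. Now apply proposition \ref{stations}(iii) and lemma \ref{ends}(B).
\end{proof}

\begin{lemma}\label{moves}
Let $m_3,\dots,m_n$ be successively small enough, and let $c$ be a station. Every path in $\C\setminus\{c_1,\dots,c_n\}$ between two wells of $\Omega_c$ is homotopic to a product of moves from a finite family.
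\end{lemma}

\begin{proof}
For $j\ge3$, center the plane at $c_j$, magnify it by $m_j^{-1/3}$, subtract a constant from $\Omega_c$, and divide the action by $m_j^{2/3}$. Associate with $j$ the Hill model whose quadratic part is the Hessian at the well where body $j$ was placed, and use its principal axes. With $j=2$ associate the two-center model, with $c_1,c_2$ on the real axis. In either case, on a fixed large compact set avoiding the model's centers, the potential takes the form
\begin{equation}\label{perturbed}
W_1(z)+\sum_l\frac{\mu_l}{|z-a_l|}.
\end{equation}
Here $W_1$ is $C^2$-close to the model potential $W$, the $\mu_l$ are small, and the $a_l$ are close to the wells $\pm p$ of $W$. The sum accounts for the later bodies that lie near $\pm p$. These errors are as small as we wish once $m_j$ is small and the later masses are smaller still. (See the appendix.)

\emph{Step 1: a move through each gap.} Take $z_0$ and $\xi$ from lemma \ref{model}. Choose $\delta$ so small that the lemma applies within $2\delta$ of $z_0$, and that paths this close to $z_0$ avoid the centers, and avoid the wells on the support of $\xi$. We also ask that $W$ increase along rays from $\pm p$ out to distance $\delta$. Choose $\tau_1$ beyond the support of $\xi$, with $z_0$ within $\delta/4$ of a well for $|\tau|\ge\tau_1$.

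Minimize the action of \eqref{perturbed} over paths which are within $\delta$ of $z_0$ on $[-\tau_1,\tau_1]$, are within $\delta$ of the corresponding well at other times, and satisfy $B_c'(z)\xi=0$.

Let the errors in \eqref{perturbed} tend to zero. For a competitor, freeze $z_0$ outside a long interval and correct it by a small multiple of $\xi$. It stays away from the $a_l$, so the upper limit of the minimum values is at most $B(z_0)$. The terms $\mu_l/|z-a_l|$ are positive. So lower semicontinuity and lemma \ref{model} show that the minimizers converge locally uniformly to $z_0$.

The potential \eqref{perturbed} increases along rays in the annuli $\delta/2\le|z\mp p|\le\delta$. Radial projection then shows that the ends of a minimizer stay within $\delta/2$ of $\pm p$. Thus no distance constraint is active. Off the support of $\xi$ the minimizers are collision-free by \cite{CY}, and on it they stay away from all the bodies. They are solutions, by the second remark after definition \ref{def:bridge}. Lemma \ref{ends}(B) now selects a move. Its paths lie in the upper half plane until they are near $z_0(0)$, cross the gap, and then remain in the lower half plane.

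\emph{Step 2: generation.} Let $P=\{c_1,\dots,c_n\}$ and $D_2=\C$. For $j\ge3$ let $D_j$ be a disc about $c_j$, of large fixed radius in the magnified coordinates. We prove by downward induction on $j$ that moves generate all paths in $D_j\setminus P$ between wells of $\Omega_c$.

Let $D$ be the upper or lower open half of $D_j$. If $D$ contains no later body, then it contains exactly one well and is contractible. Otherwise let $l$ be the first later body in $D$. Then $D_l\subset D$ contains all the bodies and all the wells that lie in $D$, and $D_l\setminus P\to D\setminus P$ is a homotopy equivalence. In both cases, moves generate the paths in $D\setminus P$ between wells. By van Kampen's theorem, these paths and one crossing of each gap generate the paths in $D_j\setminus P$. Step 1 supplies the crossings. The case $j=2$ is the lemma.
\end{proof}

\section{Proof of Lemma \ref{generate}}\label{sec:gen}

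\begin{lemma}\label{mass}
Let $K^+$ be a restricted bridge. For small $m>0$, the problem with an added body of mass $m$ has a bridge uniformly close to $K^+$.
\end{lemma}

\begin{proof}
For a lift, let $a$ be the action on $K$, and extend the vector $\xi$ of $K$ by zero in the variable $z$. For a move, let $a=A(c)$, and extend $\xi$ by zero in the variable $Z$. Fix a small $\delta$. Minimize $A_m$ over the pairs within $\delta$ of $K^+$ which satisfy $\zeta_2(0)>0$ and $A_m'\xi=0$.

A member of $K^+$ meets the constraint after a correction $u\xi$ with $u=O(m)$. So by \eqref{split} the minimum is at most $a+\tilde m(b+o(1))$.

On the other hand, every admissible pair has $A(Z)\ge a-O(m^2)$. For a move this holds because $c$ is a local minimum of $V$. For a lift, the constraint gives $A'(Z)\xi=O(m)$. A correction $u\xi$ with $u=O(m)$ makes this derivative zero and changes $A$ by $O(m^2)$, and then (B2) applies.

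Minimizers therefore satisfy $A(Z)\le a+o(1)$ and $B^m_Z(z)\le b+o(1)$. Consider a locally uniform limit of minimizers as $m\to0$. It satisfies the limiting constraint. By lower semicontinuity, first $Z\in K$ or $Z\equiv c$, and then $(Z,z)\in K^+$.

Fix a large $\tau_0$. Replacing the two ends of a minimizer by the tails with the same values at $\pm\tau_0$ gives an admissible pair when $m$ is small. By subsection \ref{tails}, the ends already are these tails. So the convergence to $K^+$ is uniform, and the distance constraint is not active. The minimizers are thus solutions in the class of $K^+$. They form a uniformly compact set, which satisfies (B1) by continuity and (B2) by construction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{generate}]
Write $M_n$ for the reduced space of the first $n$ bodies. We show by induction that finitely many bridges generate all paths in $M_n$ between stations. For $n=2$ there is one station and $M_2$ is contractible.

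Forgetting the last body is a fibration $M_{n+1}\to M_n$, whose fiber over $c$ is $\C\setminus\{c_1,\dots,c_n\}$. Take one lift of each bridge for $n$ bodies, the moves of lemma \ref{moves} over each station, and all their time reversals. Choose $m_{n+1}$ so small that lemma \ref{mass} applies to all of them. Identify each new station with the nearby pair $(c,p)$.

Let $\gamma$ be a path between new stations. Its projection to $M_n$ is homotopic to a product of bridges. Lift each factor. The lifts need not end at matching wells, but we can join them to each other, and to the ends of $\gamma$, by moves. The resulting path differs from $\gamma$ by a loop whose projection is contractible. That loop is homotopic to a loop in a fiber, and so to a product of moves. This completes the induction. Each stage imposes finitely many smallness conditions on the masses not yet chosen, so all the conditions can be met.

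Finally, vary all $N$ masses slightly. The proof of lemma \ref{mass}, with the variable $z$ omitted, shows that each of the finitely many bridges persists in its class. So the good masses contain an open set.
\end{proof}

\section{Passing total collision, and Proofs of Lemma \ref{shadow} and Theorems \ref{main} and \ref{infinite}}\label{sec:shadow}

In this section $r=\|q\|$, and $s\in\C P^{N-2}$ is the shape of $q$. A prime now denotes McGehee's derivative $r^{3/2}d/dt$. Put $u=r^{1/2}\dot r$, $b=Jr^{-1/2}$ and $w=s'$, and regard $U$ as a function of shape by restricting it to the unit sphere. The reduced equations are
\begin{equation}\label{McG}
\begin{gathered}
r'=ur,\qquad b'=-\tfrac12ub,\qquad u'=\tfrac12(|w|^2+b^2)+hr,\\
w'+\tfrac12uw+2b\,iw=\nabla U(s),\qquad u^2+b^2+|w|^2=2U(s)+2hr,
\end{gathered}
\end{equation}
where $w'$ is the covariant derivative.

Let $\mathcal O_c$ be the set of nonzero configurations of small size whose shape is close to that of the station $c$. By the stable manifold theorem, for $X\in\mathcal O_c$ and $h'$ near $h$ there is a unique solution of energy $h'$ which starts at $X$ and falls into total collision with its shape staying near $c$. It has zero angular momentum, and its initial velocity $v(X,h')$ is smooth in $(X,h')$. The tails of subsection \ref{tails} are solutions of this kind. Let $S(X)$ be the integral of $L+h$ along the solution with $h'=h$. Then $dS=-\la v(X,h),dX\ra$.

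\subsection{The passage}
\begin{lemma}\label{passage}
Let $X,\tilde X$ range over a compact subset of $\mathcal O_c$. For small $J\ne0$ there is a smooth family of solutions, with energy $h$ and angular momentum $J$, from $X$ to a rotated copy $e^{i\theta}\tilde X$, whose shapes stay near $c$. Let $P$ and $e^{i\theta}\tilde P$ be the initial and final velocities. Then $P\to v(X,h)$ and $\tilde P\to-v(\tilde X,h)$ in $C^1$ as $J\to0$.
\end{lemma}

\begin{proof}
By time reversal we may take $J>0$. Use a chart in which the shape of $c$ is $s=0$. Define $\sigma$ and $\varrho>0$ by $u=\varrho\tanh\sigma$ and $b=\varrho\sech\sigma$. From \eqref{McG},
\[
\sigma'=(U+2hr)/\varrho,\qquad r=J^2\cosh^2\sigma/\varrho^2 .
\]
Put $\varepsilon=hJ^2\cosh^2\sigma$. For small $(s,w,\varepsilon)$, the energy relation gives $\varrho$ and $hr$ as smooth functions of these variables. With $\sigma$ as time, $(s,w)$ therefore obeys a system whose right side is smooth in $(s,w,\varepsilon,\tanh\sigma,\sech\sigma)$ and vanishes at $s=w=0$. The zero solution is the homographic motion. The Hessian of $U$ at $s=0$ is $U(0)H$, so the linearization at $\varepsilon=0$ is
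\begin{equation}\label{linear}
s_{\sigma\sigma}+\tanh\sigma\,s_\sigma+4\sech\sigma\,is_\sigma-2Hs=0 .
\end{equation}
This is the Euler--Lagrange equation of $Q_H$.

We claim that the Dirichlet problem for the operator in \eqref{linear} on $[-\sigma_1,\sigma_2]$ has a bounded inverse in the uniform norm, with one bound for all large $\sigma_1,\sigma_2$. If not, translate a sequence of approximate solutions to their maximum points and pass to a limit. The limit is nonzero and bounded. It may solve $s_{\sigma\sigma}\pm s_\sigma=2Hs$, either on $\R$ or on a half-line with zero boundary value. This is impossible because $H>0$. Or it may solve \eqref{linear} on $\R$. Then it decays like $e^{-\gamma|\sigma|}$ with $\gamma>1$, again because $H>0$. Hence $Q_H(s)=0$, contrary to proposition \ref{stations}(ii). This proves the claim.

Suppose that the boundary shapes are small and that $\varepsilon$ is small at both ends. The implicit function theorem then gives a unique small solution of the nonlinear problem. Its derivatives with respect to the boundary shapes and $\sigma_1,\sigma_2$ are bounded uniformly in $J$, and its first derivatives in $\sigma_1,\sigma_2$ are small. The Jacobian of the two boundary values of $\log r$ with respect to $(\sigma_1,\sigma_2)$ is close to twice the identity. So we can use the boundary sizes as parameters in place of $\sigma_1,\sigma_2$.

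Fix these sizes and let $J\to0$. Then $\sigma_1,\sigma_2\to\infty$. Near each end the solution converges to a small solution, on a half-line, of the system with $\tanh\sigma=\mp1$ and $\sech\sigma=0$. That system is \eqref{McG} with $J=0$, so the limits are the collision and ejection solutions. The bounds on derivatives upgrade the convergence to $C^1$.
\end{proof}

The first variation of $\int(L+h)\,dt$ along this family is $-\la P,dX\ra+\la\tilde P,d\tilde X\ra+J\,d\theta$. So there is locally a function $e(X,\tilde X)$ with
\begin{equation}\label{de}
de=\la v(X,h)-P,dX\ra+\la\tilde P+v(\tilde X,h),d\tilde X\ra .
\end{equation}
This form is invariant under separate rotations of $X$ and $\tilde X$, and it takes the values $-J$ and $J$ on their generators. Thus
\[
e=e_0(X,\tilde X)+J\big(\arg\zeta_2(\tilde X)-\arg\zeta_2(X)\big),
\]
where $e_0$ is single valued and invariant under both rotations. By lemma \ref{passage} we can normalize $e_0$ so that it tends to $0$ in $C^2$ as $J\to0$.

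\subsection{The first and last legs}
Let $U_0$ be the minimum of $U$ on the unit sphere. In the ball $r\le U_0/2|h|$ we have $U+h\ge U/2\ge|h|$. Minimize $\int(L+h)\,dt$, with free time, over paths in this ball from $x$ to total collision. A path reaching the boundary has action at least a constant times $|h|^{-1/2}$, while the radial path from $x$ has action bounded independently of $h$. So for small $|h|$ the minimizers stay in the interior. They form a compact family. They have energy $h$, and by Marchal's theorem they have no collision before the end.

A solution ending in total collision approaches the set of central configurations, with $w\to0$ \cite{Wintner}. If one of its limit shapes were spiraling, it would stay near that restpoint of \eqref{McG} for arbitrarily long McGehee times. The variation used in lemma \ref{ends}(A) would then lower its action. By proposition \ref{stations}(i), each minimizer therefore tends to a station.

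Among the stations that occur, choose $c_x$ with the largest normalized potential $U(c_x)$. Reverse time. Along a minimizer that leaves total collision at a station $c$, \eqref{McG} gives
\[
u-\sqrt{2U(c)}=\tfrac12\int_{-\infty}|w|^2+O(r).
\]
We argue with this identity as with \eqref{dissip}. Let minimizers ending at $c_x$ converge to one ending at $c'$. Then $U(c')\ge U(c_x)$, so equality holds and the integrals are uniformly small near collision. A solution that starts close to a restpoint cannot leave a fixed neighborhood of it unless this integral exceeds a fixed amount. So $c'=c_x$, and the shapes converge uniformly.

Keep the minimizers ending at $c_x$ in one homotopy class, which we call $\beta_x$. Stop them on a small sphere $r=r_0$. The result is a compact set $K_x$ of \emph{legs}. A nearby leg is a path $\gamma$ from $x$ to this sphere, parameterized proportionally on $[0,1]$, together with its duration. On nearby legs,
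\[
\Lambda_x(\gamma)=\int_\gamma(L+h)\,dt+S(\gamma(1))
\]
is the action of a path from $x$ to total collision. So it attains its minimum exactly on $K_x$. Define $c_y,\beta_y,K_y,\Lambda_y$ in the same way.

\subsection{Proof of Lemma \ref{shadow}}
Let the bridge $b_j$ consist of $K_j$ and $\xi_j$, with action $a_j$. Choose one large $\tau_0$ for the whole finite family, beyond the supports of the $\xi_j$. Our variables are the following.
\begin{itemize}
\item Legs $\gamma_x,\gamma_y$ in small closed neighborhoods of $K_x,K_y$.
\item Paths $Z^j$ on $[-\tau_0,\tau_0]$ in small closed neighborhoods of $K_j$, with $\zeta_2(0)>0$ and $A'(Z^j)\xi_j=0$. We extend them to $\R$ by tails.
\item Scales $\lambda_j$ in small closed intervals about $(-a_j/6\pi h)^{1/2}$. This is the scale at which $K_j$ has energy $h$.
\end{itemize}
All these neighborhoods are chosen once, independently of the word and of $J$. By compactness and (B2), there is a $\Gamma>0$ such that $A(Z^j)\ge a_j+\Gamma$ on the boundary of the $j$th neighborhood. The same holds for the legs.

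At scale $\lambda_j$, the $j$th segment runs from $\tilde X_j=\lambda_j^2\rho(\tau_0)^2Z^j(-\tau_0)$ to $X_j=\lambda_j^2\rho(\tau_0)^2Z^j(\tau_0)$. Put $X_0=\gamma_x(1)$ and $\tilde X_{k+1}=\gamma_y(1)$, and define
\[
F=\Lambda_x(\gamma_x)+\Lambda_y(\gamma_y)+\sum_{j=1}^k\left(\lambda_jA(Z^j)+2\pi h\lambda_j^3\right)+\sum_{j=0}^ke(X_j,\tilde X_{j+1}).
\]
The argument of $\zeta_2$ is continued along each leg from its fixed end, and along each segment from $\tau=0$. It is bounded on our neighborhoods. So each term $e$ has $C^2$ norm at most $\eta$, where $\eta\to0$ as $J\to0$. Each variable occurs in at most two of these terms.

\emph{A critical point.} Let $\Phi$ be the maximum of $F$ over the scales. It is lower semicontinuous and has a minimum. Put $G_j(A)=\max_\lambda(\lambda A+2\pi h\lambda^3)$, an increasing function whose slope is bounded below.

At a minimum point of $\Phi$, replace $Z^j$ by a member of $K_j$, and call the new value $\Phi'$. Take scales that realize $\Phi'$, and change only $\lambda_j$, to the maximizer for $G_j(A(Z^j))$. Used with the original $Z^j$, these scales give
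\[
\Phi\ge\Phi'+G_j(A(Z^j))-G_j(a_j)-4\eta .
\]
Since $\Phi\le\Phi'$, we get $A(Z^j)\le a_j+C\eta$, with $C$ independent of $k$. The same argument applies to the legs. So for small $J$, all the paths are interior to their neighborhoods.

The Hessian of $F$ in the scales is tridiagonal. Its diagonal entries are $12\pi h\lambda_j+O(\eta)$ and the others are $O(\eta)$, so it is negative definite. Since $A(Z^j)$ is close to $a_j$, the maximizing scales are interior. They are unique and depend smoothly on the other variables. We thus have a constrained critical point of $F$.

The terms $e$ do not change when we vary along $\xi_j$. The function $F$ does not change when a single $Z^j$ is rotated, because the two terms in $J\arg\zeta_2$ cancel. As after definition \ref{def:bridge}, the constraints on $Z^j$ have no multipliers.

\emph{The pieces fit.} The $j$th segment solves Newton's equations, with some energy $h_j$. Let $h_j^\pm$ be the energies of its tails. They are close to $h$. The term $\lambda_jA+2\pi h\lambda_j^3$ is the integral of $L+h$ over the segment and its tails. By \eqref{de}, stationarity in $X_j$ says that the final velocity of the segment is
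\begin{equation}\label{match}
P+\Delta,\qquad \Delta=v(X_j,h_j^+)-v(X_j,h),
\end{equation}
where $P$ belongs to the next passage. At $X_j$, the velocities $P$ and $v(X_j,h)$ both have energy $h$. Expanding the kinetic energy, we find
\[
h_j-h=h_j^+-h+\la P-v(X_j,h),\Delta\ra=(h_j^+-h)(1+o(1)),
\]
since $\|\Delta\|\le C|h_j^+-h|$. The same relation holds with $h_j^-$. So $h_j^--h$, $h_j-h$ and $h_j^+-h$ have the same sign.

Now vary $\lambda_j$. By stationarity in the paths, we may hold $X_j$ and $\tilde X_j$ fixed while doing so. The durations of the segment and of its tails all increase with $\lambda_j$, and the derivative of an action with respect to its duration is minus the energy. So a combination of $h-h_j^-$, $h-h_j$ and $h-h_j^+$ with positive coefficients vanishes. Hence all three vanish. Thus $\Delta=0$ in \eqref{match}, and the segment joins both adjacent passages smoothly.

Stationarity in its duration gives each leg the energy $h$. Stationarity in its endpoint shows that its velocity differs from that of the adjacent passage by a radial vector. The two velocities have the same length and radial components of the same sign, so they are equal.

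Run $\gamma_y$ backwards, and rotate the successive pieces by the angles $\theta$ of the passages. They then form one solution, with energy $h$ and angular momentum $J$, from $x$ to a rotated copy of $y$. The passages stay in contractible parts of $M$, so the class of the solution is $\beta_xb_1\cdots b_k\beta_y^{-1}$. For fixed $J$ all the pieces lie in one compact subset of $\Eh$, and their durations are bounded above and below. \qed

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma$ be a path from $[x]$ to $[y]$. By lemma \ref{generate}, $\beta_x^{-1}\gamma\beta_y$ is homotopic to a product of bridges. If the product is empty, use a bridge followed by its reversal. Apply lemma \ref{shadow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
Let $D$ be the set of points of $M$ whose shape lies in a small ball about that of $c_x$, and let $\beta=\beta_x^{-1}$. For each element $g$ of the finite set, fix a nonempty product of bridges representing $\beta_x^{-1}g\beta_x$. Apply lemma \ref{shadow}, with $y=x$, to the product for $g_1\cdots g_k$. Let $t_n^k$ be a time in the passage that follows the bridges for $g_n$.

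These solutions lie in one compact subset of phase space. The times $t_n^k$ lie between two fixed positive multiples of $n$. Let $k\to\infty$ along a diagonal subsequence. The solutions converge on compact time intervals, and $t_n^k\to t_n$. Homotopy classes are preserved under uniform convergence in a compact subset of $\Eh$, so the limit is the required solution.
\end{proof}

\section{Appendix}
We list the critical points of the two models and prove proposition \ref{stations}.

\emph{The models.} In the two-center model, the critical points off the real axis are $\pm i\sqrt3/2$, with eigenvalues $9/4$ and $3/4$. Each gap contains one nondegenerate critical point, at which the vertical eigenvalue is $1-\sum\frac12r_j^{-3}$. At the origin this is $-7$. Since $\partial W/\partial z_1>0$ at $z=1.2$, each outer critical point is within $0.7$ of a center, and its vertical eigenvalue is below $-0.45$.

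Hill's model has wells at $\pm i\beta^{-1/3}$, with eigenvalues $\alpha-\beta$ and $3\beta$. It has saddles at $\pm\alpha^{-1/3}$, with eigenvalues $3\alpha$ and $\beta-\alpha<-1/8$.

\begin{proof}[Proof of Proposition \ref{stations}]
We use induction on $n$. The case $n=2$ is the two-center model. Let $m$ be the mass of the new body.

(iii) Suppose the new body is placed at a well $p$ with eigenvalues $\alpha>\beta$. Outside a small disc about $p$, the new function $\Omega_c$ is a small perturbation of the old one, and the critical points persist with their types.

Let $\tilde\Omega$ be the new function without the term of the new body. The equation for a central configuration says that $\nabla\tilde\Omega(c_n)=0$. At a critical point of $\Omega_c$ in the disc, $m|z-c_n|^{-2}=|\nabla\tilde\Omega(z)|$ is comparable to $|z-c_n|$. So $|z-c_n|$ is comparable to $m^{1/3}$. As $m\to0$, the function
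\[
\zeta\mapsto m^{-2/3}\left(\Omega_c(c_n+m^{1/3}\zeta)-\tilde\Omega(c_n)\right)
\]
converges to Hill's model, smoothly on compact sets avoiding $0$. Hence $p$ is replaced by two spiraling saddles and two wells, and the eigenvalues at these wells tend to $\alpha-\beta$ and $3\beta$. This also gives the form \eqref{perturbed}.

Measure eigenvalues in units of $3/4$. The limiting pairs come from $(3,1)$ by iterating $(a,b)\mapsto(a-b,3b)$ and putting the larger entry first. Exactly one entry of each pair is divisible by $3$. So the entries are distinct positive integers, and the larger is at least $3$. The limiting eigenvalues therefore satisfy
\begin{equation}\label{bounds}
\alpha-\beta\ge\tfrac34,\qquad \alpha\ge\tfrac94,\qquad \beta\ge\tfrac34 .
\end{equation}
There are finitely many stages, so the true eigenvalues are as close to these limits as we wish.

(ii) As $m\to0$, the operator $H$, written in the mass metric, tends to the direct sum of the old $H$ and $D^2\Omega(p)$. Both assertions are open conditions on $H$. So it suffices to prove them for $H=\diag(\alpha,\beta)$ on $\C$, subject to \eqref{bounds}. Put $T=\diag(\frac52,\frac32)$. Then $iT-2i$ is symmetric, and an integration by parts gives
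\[
Q_H(w)=\int\cosh\sigma\Big[\big|w_\sigma+(\tanh\sigma+i\sech\sigma)Tw\big|^2+\la(2H-T^2+T)w,w\ra\Big]d\sigma .
\]
Since $T^2-T=\diag(\frac{15}4,\frac34)$, we have $2H-T^2+T\ge\frac34$.

(i) Take a sequence of non-spiraling central configurations with $m\to0$. They stay away from collisions, by Shub's argument \cite{Shub}. Indeed, pass to a subsequence and consider a maximal cluster whose diameter tends to zero. The outside bodies exert only a bounded tidal field on it, and its total mass is bounded below. Pairing the equations of its members with their positions relative to its center of mass gives $\sum m_im_j/r_{ij}\le C\sum m_im_jr_{ij}^2$, summed over the cluster. This is impossible.

The forces are therefore bounded, and so are the configurations. A limit $(c,p)$ consists of a central configuration $c$ and a critical point $p$ of $\Omega_c$. The Hessians tend to $D^2V(c)\oplus D^2\Omega_c(p)$, so neither $c$ nor $p$ is spiraling. By induction, $c$ is a station and $p$ is a well. Uniqueness in the implicit function theorem shows that the late terms of the sequence are stations.

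The same compactness argument shows that (i) survives small changes of all the masses, and (ii) is an open condition.
\end{proof}

\end{document}
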